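\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\textbf{(\arabic*)},listparindent=\parindent}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\rad}{\mathfrak r}
\newcommand{\app}{\mathrm{app}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{ALH Gravitational Instantons as\\ Moduli Spaces of Monopoles on Flat $3$-Tori}
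\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We realize every ALH gravitational instanton as a moduli space of Bogomolny monopoles with its $L^2$ metric. This settles the ALH case of the modularity conjecture. The monopoles have structure group $\SO(3)$, live on a flat $3$-torus, have sixteen Dirac singularities, and are symmetric under $x\mapsto -x$.

We describe the cylindrical end by gluing eight Prasad--Sommerfield monopoles into a Dirac monopole of large mass. We also compute the hyperk\"ahler periods. They are given by the positions of the singularities, read as a homomorphism from the $E_8$ lattice to the torus.
\end{abstract}

\tableofcontents

\section{Introduction}

Beginning with Kronheimer's construction of the ALE spaces, many complete hyperk\"ahler $4$-manifolds have been recovered from gauge theory. This paper is about those whose end is a cylinder.

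\begin{definition}[ALH Gravitational Instantons]
A \emph{gravitational instanton} is a complete, connected, non-compact, non-flat hyperk\"ahler $4$-manifold $(X,g,\omega_1,\omega_2,\omega_3)$ with $\int_X|\Rm|^2<\infty$. It is of type \emph{ALH} if it is asymptotic to a flat half-cylinder over a $3$-torus.
\end{definition}

Sun and Zhang (\cite{SZ}) showed that there are six types: ALE, ALF, ALG, ALG$^*$, ALH and ALH$^*$. The \emph{modularity conjecture}, attributed to Boalch (\cite{Boa}; see \cite{FMSW,FY}), predicts that all gravitational instantons are gauge-theoretic moduli spaces. For the ALE spaces this is \cite{Kro89}, and ALF spaces arise from monopoles on $\R^3$ (\cite{AH,CK}). For the ALG and ALG$^*$ spaces one uses Hitchin's equations. Fredrickson, Mazzeo, Swoboda and Weiss (\cite{FMSW}) and Cao (\cite{Cao1,Cao2}) have recently proved modularity theorems in that setting. Doubly periodic monopoles were proposed by Cherkis and Ward (\cite{CW}) as a source of further examples, which should be of type ALH$^*$; we do not study them here.

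ALH metrics have been constructed by solving a Monge--Amp\`ere equation (\cite{Hein}) and by desingularizing $(\R\times T^3)/\pm1$ (\cite{BM}). Chen and Chen (\cite{CC}) classified them; up to isometry they depend on $30$ parameters. To our knowledge, not one of them had been shown to be the $L^2$ metric of a moduli space. We show that all of them are.

Let $\Lambda\subset\R^3$ be a lattice and $T=\R^3/\Lambda$. The involution $\iota(x)=-x$ reverses the orientation of $T$, and its fixed set $O=\frac12\Lambda/\Lambda$ has eight points.

\begin{definition}[Symmetric Monopoles]\label{def:monopole}
Let $S\subset T\setminus O$ be finite and $\iota$-invariant. Let $E\to T\setminus S$ be an oriented Euclidean vector bundle of rank $3$, viewed as a bundle of Lie algebras $\mathfrak{so}(3)$. Suppose that $\iota$ is lifted to an involution of $E$ which is the identity on the fibres over $O$. A \emph{symmetric monopole} consists of a connection $A$ on $E$ and a section $\Phi$ of $E$ such that
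\[
*F_A=d_A\Phi,\qquad \iota^*A=A,\qquad \iota^*\Phi=-\Phi,
\]
with a Dirac singularity of weight one at each point of $S$ (Subsection~\ref{ss:complex}).
\end{definition}

Write $E_8=\{x\in\Z^8\cup(\Z+\frac12)^8:\sum x_j\in2\Z\}$. Its \emph{roots} are the $240$ vectors $\pm e_i\pm e_j$ and $\frac12(\pm1,\dots,\pm1)$, the latter with an even number of minus signs. A point $p=(p_1,\dots,p_8)\in(\R^3)^8$ defines a homomorphism
\[
h_p:E_8\to T,\qquad x\mapsto x\cdot p=\textstyle\sum_jx_jp_j \mod\Lambda .
\]
We call $p$ \emph{admissible} if $h_p$ vanishes on no root and on none of the vectors $2e_j$. Let $\cP$ be the set of admissible points. For $p\in\cP$, the set $S=\{\pm p_1,\dots,\pm p_8\}\subset T\setminus O$ has sixteen elements. There are sixteen possible bundles $E$, and $p$ singles out one of them (Subsection~\ref{ss:types}). We denote by $\M(p)$ the space of symmetric monopoles on this bundle modulo $\iota$-equivariant gauge transformations. It carries the metric $\int_T(|a|^2+|\varphi|^2)$.

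\begin{theorem}[Geometry of the Moduli Space]\label{thm:ALH}
For every lattice $\Lambda$ and every $p\in\cP$, the moduli space $\M(p)$ is an ALH gravitational instanton. In particular, it is nonempty, connected and complete.
\end{theorem}

The \emph{period map} of a gravitational instanton $X$ is $\varpi=(\int\omega_1,\int\omega_2,\int\omega_3):H_2(X;\Z)\to\R^3$. Let $\rad\subset H_2(X;\Z)$ be the radical of the intersection form. Let $\Lambda^*=\{k:\langle k,\Lambda\rangle\subset2\pi\Z\}$.

\begin{theorem}[Periods]\label{thm:periods}
The end of $\M(p)$ is asymptotic to $\R_+\times\R^3/2\Lambda^*$ with $\vol(T)$ times the Euclidean metric. Moreover, $\varpi(\rad)=16\pi^2\Lambda$, and there is an isometry $H_2(\M(p);\Z)/\rad\cong E_8(-1)$ under which $\varpi\equiv16\pi^2h_p$ modulo $16\pi^2\Lambda$.
\end{theorem}

\begin{theorem}[Modularity of ALH Spaces]\label{thm:modular}
Every ALH gravitational instanton is isometric to some $\M(p)$, by an isometry which matches the three K\"ahler forms.
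\end{theorem}

\begin{remark}
The choice of moduli problem was suggested by physics. ALH spaces are expected to be Coulomb branches of the E-string theory on a $3$-torus (compare \cite{GMS}). Such Coulomb branches have been described by $\mathrm{Spin}(8)$-instantons on $\R\times T^3$ (\cite{OSTY}), and our monopoles are formally the Nahm transforms of these instantons (compare \cite{Cha}). A related quotient construction of K3 metrics, on $T^4/\pm1$, was proposed in \cite{KTZ}. None of these predictions is used in the proofs. Singular monopoles on $3$-tori, without the symmetry, are classified holomorphically in \cite{CH}.
\end{remark}

The main tool is the large mass gluing method of Wang and Kimura (\cite{WK}). They insert Prasad--Sommerfield (PS) monopoles into a Dirac monopole, match each mass with the constant term of the Higgs field, and correct the result with a right inverse that is bounded independently of the mass. The method goes back to Taubes (\cite{JT}) and was developed in \cite{Oli,Fos,Esf}. In our setting the symmetry forces $\Phi$ to vanish on $O$, and the sixteen singularities leave room for exactly eight PS monopoles. These are therefore pinned at $O$. The only continuous parameters left are the mass and a flat connection, and they sweep out a half-cylinder. The paper is arranged as follows.
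\begin{itemize}
\item In Section~\ref{s:prelim}, we set up the moduli space, rule out reducible solutions, and prove a compactness theorem.
\item In Sections~\ref{s:dirac}, \ref{s:approx} and \ref{s:genuine}, we classify the relevant Dirac monopoles, glue in the PS monopoles, and compute the metric on the resulting family.
\item In Section~\ref{s:end}, we show that this family contains every monopole of large mass, which proves Theorem~\ref{thm:ALH}.
\item In Section~\ref{s:periods}, we compute the periods and apply the Torelli theorem of \cite{CC}. Deducing modularity from a Torelli theorem is also the plan of \cite{FMSW,Cao1}.
\end{itemize}

Two difficulties remain after the gluing. First, the periods are integrals over compact cycles, which the gluing does not see. We recover them from the holonomy at infinity of eight line bundles, together with the symmetries of $\cP$. Second, the conditions $h_p(2e_j)\neq0$ exclude some smooth ALH spaces from any one description. We get around this with the Weyl group of $E_8$ and the kissing number in dimension $8$.

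\section{Preliminaries}\label{s:prelim}

\subsection{Deformation Complexes}\label{ss:complex}

On a ball around a point of $S$, let $r$ be the distance to the centre and put $V=\frac1{2r}$. The Hopf map $\pi$ from a ball in $\R^4$ has a connection form $\theta$ with $d\theta=*dV$, and $Vg_T+V^{-1}\theta^2$ is the flat metric on $\R^4$. The \emph{lift} of $c=(A,\Phi)$ is the circle-invariant connection $\pi^*A-V^{-1}\Phi\,\theta$. It is anti-self-dual precisely when $c$ solves the Bogomolny equation (\cite{Kro85,Pau}).

We say that $c$ has a \emph{Dirac singularity of weight one} if its lift extends smoothly over the origin, and the circle acts on the fibre there by the standard inclusion $\SO(2)\subset\SO(3)$. In that case $V^{-1}\Phi$ lifts to a smooth section of norm one at the origin, so $|\Phi|=V+O(1)$. The extensions are regarded as part of $E$. Near $S$, smoothness always refers to the lift.

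A \emph{configuration} is a smooth $c=(A,\Phi)$ with the symmetry and the singularities of Definition~\ref{def:monopole}. A \emph{pair} $\xi=(a,\varphi)$ is a difference of configurations. Put
\begin{gather*}
e(c)=*F_A-d_A\Phi,\qquad Q(\xi,\xi)=\tfrac12*[a\wedge a]-[a,\varphi],\\
d_1u=(-d_Au,-[\Phi,u]),\qquad d_2\xi=*d_Aa-d_A\varphi-[a,\Phi],\qquad D=d_2\oplus d_1^*,
\end{gather*}
with $Q$ symmetric and bilinear. Then $e(c+\xi)=e(c)+d_2\xi+Q(\xi,\xi)$. In a constant frame of $T$, the four components of a pair are odd under $\iota$. The components of $D\xi$, and of the sections $u$ on which $d_1$ and $D^*$ act, are even. These parities are imposed throughout. The symbol $\#$ stands for any bilinear expression with constant coefficients built from the Lie bracket.

Near $S$, a pair lifts to $\pi^*a-V^{-1}\varphi\,\theta$, a section $u$ lifts to $\pi^*u$, and a value $f$ of $D$ lifts to $V^{-1}\pi^*f$. Up to constant factors, $D$ and $Q$ then become the linear and quadratic terms of the anti-self-duality equation in Coulomb gauge. The $L^2$ norm of pairs and the pairing $\langle f,u\rangle$ are preserved, again up to a constant factor. Sobolev norms $L^2_k$ are defined using $\nabla_A$ away from $S$ and the lifts near $S$. Thus $D:L^2_{k+1}\to L^2_k$ is Fredholm. Its index depends only on $E$, since the configurations form an affine space.

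Since $T$ is flat, the Weitzenb\"ock formulas (see \cite[Section 2.1]{WK}) are
\begin{equation}\label{eq:weitz}
\begin{aligned}
\|D^*u\|_{L^2}^2&=\|u\|_\cE^2+\langle e(c)\#u,u\rangle,\qquad \|u\|_\cE^2:=\|\nabla_Au\|_{L^2}^2+\|[\Phi,u]\|_{L^2}^2,\\
\|D\xi\|_{L^2}^2&=\|\xi\|_\cE^2+\langle F_A\#\xi+d_A\Phi\#\xi,\xi\rangle.
\end{aligned}
\end{equation}
We use the second one only for $\xi$ supported away from $S$.

Constant complex structures $I_1,I_2,I_3$ on $\R^4$ act on the components of pairs and preserve their parity. For these, $e$ is the hyperk\"ahler moment map of the gauge group. We put $\K(c)=\|\Phi\|^2_{L^2}$, which is finite.

\begin{proposition}\label{prop:smooth}
Suppose that all symmetric monopoles on $E$ have trivial stabilizer. Then their moduli space is a smooth hyperk\"ahler manifold of dimension $\operatorname{ind}D$, with tangent spaces $\ker D$. Moreover:
\begin{steps}
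\item The curvature $\Theta$ of the Coulomb connection, whose horizontal spaces are $\ker D$, satisfies $\Theta(I_b\xi,I_b\xi')=\Theta(\xi,\xi')$ for $b=1,2,3$.
\item If the dimension is positive, no component is compact.
\end{steps}
\end{proposition}
\begin{proof}
By \eqref{eq:weitz}, $D$ is onto at every monopole. The first assertion now follows from the slice theorem and the hyperk\"ahler quotient construction (\cite{DK,Pau,HKLR}). Differentiating the equation $d_1^*\xi=0$ shows that $\Theta(\xi,\xi')=\pm2(d_1^*d_1)^{-1}\sum_\mu[\xi_\mu,\xi'_\mu]$, where the sum runs over the four components. This gives (1).

For (2), let $c(s)$ be the horizontal lift of a geodesic. Then $\ddot c$ lies in the image of $d_2^*$ and satisfies $d_2\ddot c=-2Q(\dot c,\dot c)$. So $\ddot c$ is a linear function of $Q(\dot c,\dot c)$. Since $Q$ is a quadratic hyperk\"ahler moment map, $Q(\xi,\xi)+\sum_bQ(I_b\xi,I_b\xi)=0$. We sum $\frac{d^2}{ds^2}\K=2\|\dot\Phi\|^2+2\langle\Phi,\ddot\Phi\rangle$ over a quaternionic orthonormal frame. The second terms cancel, and each quaternionic line contributes $2$. Hence $\K$ is strictly subharmonic and has no maximum.
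\end{proof}

\subsection{Topological Types and Reducible Monopoles}\label{ss:types}

Let $Y=(T\setminus S)/\iota$. It has eight punctures, and eight cone points whose links are $\R P^2$. Let $Y^\circ$ be the complement of the cone points. Then $\pi_1(Y^\circ)$ is the group $\Gamma$ of maps $x\mapsto\pm x+\lambda$ with $\lambda\in\Lambda$. Since $\Gamma$ is generated by point reflections, $Y$ is simply connected. We have
\[
H:=H_1(Y^\circ;\Z_2)=\Lambda/2\Lambda\oplus\Z_2,\qquad [x\mapsto x+\lambda]=(\lambda,0),\quad[x\mapsto-x+\lambda]=(\lambda,1).
\]

The bundle $E$ descends to $Y$, where it is classified by $w_2\in H^2(Y;\Z_2)$. By Lefschetz duality, $w_2$ is the homology class of a mod $2$ chain in $Y^\circ$ with boundary at the punctures. The weights are odd, so this boundary is the sum of all eight punctures. We call such a class a \emph{type}. The sixteen types form a torsor over $H$.

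For $p\in\cP$, join a base point to each $p_j$ by a path in the simply connected space $\R^3\setminus\frac12\Lambda$. The sum of the eight projected paths is a type $w(p)$, which does not depend on the choices. \emph{The space $\M(p)$ is defined using the bundle of type $w(p)$.} By construction,
\begin{equation}\label{eq:type}
w(\gamma_1p_1,\dots,\gamma_8p_8)=w(p)+\textstyle\sum_j[\gamma_j]\qquad(\gamma_j\in\Gamma).
\end{equation}

\begin{lemma}\label{lem:irred}
If $p\in\cP$, then every monopole in $\M(p)$ has trivial stabilizer.
\end{lemma}
\begin{proof}
A nontrivial element of the stabilizer is a rotation about a parallel line subbundle containing $\Phi$. This subbundle descends to the simply connected space $Y$, so it has an even parallel unit section $\sigma$. Thus $\Phi=\phi\sigma$, where $\phi$ is odd and harmonic, and $\phi=\frac{\epsilon_j}{2r}+O(1)$ at $p_j$ with $\epsilon_j=\pm1$. Put $p_j'=\epsilon_jp_j$, and let $\nu$ be the number of negative $\epsilon_j$.

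The oriented plane bundle $\sigma^\perp$ descends to $Y$, and its Euler class reduces to $w_2$. Take a generic section that is nonzero at the cone points and has one zero on each small sphere around a puncture. Its zero set lifts to an oriented $1$-chain $Z\subset T\setminus O$ with $\iota_*Z=-Z$. We orient $Z$ so that its arcs run from points $-p_i'$ to points $p_j'$. The Euler form is $\pm\frac1{2\pi}*d\phi$, and $\int_T*d\phi\wedge dx=0$. Hence $\int_Zdx=0$ in $\R^3$.

The involution acts freely on $Z$ and reverses its orientation, so it preserves no component. Hence $Z=Z_0-\iota_*Z_0$, where $Z_0$ consists of four arcs and some loops, and $\int_{Z_0}dx=0$. Lift each arc to a path from $-p_i'$ to $p_j'+\lambda_j$. Let $\lambda\in\Lambda$ be the sum of the four $\lambda_j$ and of the classes of the loops. Then $\sum_jp_j'+\lambda=0$. By \eqref{eq:type}, the type represented by $Z_0$ is $w(p')+(\lambda,0)=w(p)+(\lambda,\nu)$. Therefore $\lambda\in2\Lambda$ and $\nu$ is even. So $\frac12(\epsilon_1,\dots,\epsilon_8)$ is a root on which $h_p$ vanishes, contrary to admissibility.
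\end{proof}

\subsection{Compactness}

Let $c$ be a monopole, and put $\rho=|\Phi|$ and $\sigma=\Phi/\rho$. With $\Delta=\sum\partial_i^2$, we have $\Delta\rho^2=2|d_A\Phi|^2$, and $\rho$ is subharmonic away from $S$. Hence
\[
\Delta\rho=\mu-2\pi\sum_{s\in S}\delta_s,
\]
where $\mu$ is a nonnegative measure of total mass $32\pi$. Where $\rho>0$, it has density $\rho|\nabla_A\sigma|^2$. If $\bar m$ denotes the mean value of $\rho$, Green's formula gives
\begin{equation}\label{eq:green}
\rho(x)=\bar m+\frac1{2\dist(x,S)}-\int_T\frac{d\mu(x')}{4\pi\dist(x,x')}+O(1).
\end{equation}
Here and below, constants are uniform for $p$ in compact subsets of $\cP$.

\begin{lemma}\label{lem:local}
Let $c_i$ be monopoles on a Euclidean ball. Suppose either that they are smooth with $\rho_i\le C$, or that they have a Dirac singularity of weight one at the centre with $\rho_i\le V+C$. Then a subsequence converges smoothly modulo gauge on smaller balls. In the second case the lifts converge.
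\end{lemma}
\begin{proof}
In the first case, $\Delta\rho^2=2|d_A\Phi|^2$ bounds the energy locally. The corresponding instantons on the product of the ball with $\R$ have uniformly small energy on small $4$-balls. So Uhlenbeck's regularity and compactness theorems apply (\cite[Chapter 4]{DK}).

In the second case we thus have convergence away from the centre. Let $y_i(r)$ be the mean of $|V^{-1}\Phi_i|^2$ over the sphere of radius $r$. Then $y_i(0)=1$ and $y_i\le(1+2Cr)^2$. The identity for $\Delta\rho^2$ shows that $y_i''$ is twice the mean of $|\nabla_A(V^{-1}\Phi_i)|^2$. So $y_i$ is convex, and the energy of the lift over $B_r$ is a constant multiple of
\begin{equation}\label{eq:energy}
\int_0^rs\,y_i''(s)\,ds=ry_i'(r)-y_i(r)+1\le y_i(2r)-2y_i(r)+1 .
\end{equation}
This is bounded. By the removable singularities theorem, the limit has a Dirac singularity of some weight $k\ge0$, and $y_\infty(0)=k^2$. We have $k\le1$ by the bound on $y_i$. We also have $k$ odd, because $w_2\ne0$ on spheres around the centre. Thus $y_\infty(0)=1$, and \eqref{eq:energy} shows that no energy concentrates at the origin.
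\end{proof}

\begin{proposition}\label{prop:proper}
If $p_i\to p$ in $\cP$ and $c_i\in\M(p_i)$ has $\K(c_i)$ bounded, then a subsequence converges to a point of $\M(p)$. In particular, $\M(p)$ is complete.
\end{proposition}
\begin{proof}
By \eqref{eq:green}, a bound on $\K$ is equivalent to a bound on $\bar m$, and it gives the hypotheses of Lemma~\ref{lem:local}. The local gauges can be chosen equivariantly, using the radial gauge at points of $O$, and they patch in the usual way. Finally, $\K^{1/2}$ is a proper $1$-Lipschitz function on $\M(p)$, which implies completeness.
\end{proof}

\subsection{Classification of ALH Spaces}

We shall use the following two results.

\begin{theorem}[\cite{SZ}]\label{thm:SZ}
A gravitational instanton whose balls of radius $R$ have volume $O(R)$ is of type ALH.
\end{theorem}

\begin{theorem}[\cite{CC}]\label{thm:CC}
All ALH gravitational instantons are diffeomorphic to the minimal resolution $X_0$ of $(\R\times T^3)/\pm1$. The period map takes $\rad$ isomorphically onto a lattice in $\R^3$, with an orientation that is the same for all of them, and it vanishes on no class of square $-2$. If a diffeomorphism between two ALH spaces identifies their period maps, then there is an isometry between them which matches the K\"ahler forms.
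\end{theorem}

The manifold $X_0$ is also the complement of a smooth fibre in a rational elliptic surface. Consequently $\rad\cong\Z^3$ is the second homology of the end, and $H_2(X_0;\Z)/\rad\cong E_8(-1)$. Linear maps of $T^3$ realize the action of $\mathrm{SL}(3,\Z)$ on $\rad$. Taking a surface with a fibre of type $II^*$, we find an $E_8$ configuration of $(-2)$-spheres in $X_0$. The Dehn twists in these spheres fix $\rad$ and generate the Weyl group $W(E_8)$ on the quotient.

\section{Dirac Monopoles}\label{s:dirac}

\subsection{Construction of Symmetric Dirac Monopoles}

Let $\phi_0$ be the harmonic function of mean zero on $T\setminus(S\cup O)$ which is $\frac1{2r}+O(1)$ at $S$ and $-\frac1r+O(1)$ at $O$. It exists because the total flux vanishes, and it is even.

A \emph{Dirac monopole of mass $m$} is a solution $c_D=(A,(m+\phi_0)\sigma)$ of the Bogomolny equation on $T\setminus(S\cup O)$, where $A$ is $\iota$-invariant and $\sigma$ is an \emph{odd} parallel unit section. We make $L=\sigma^\perp$ a complex line bundle, with $\operatorname{ad}\sigma$ acting as $i$. Then $c_D$ amounts to a Hermitian line bundle with connection of curvature $i*d\phi_0$, together with a parallel antilinear involution covering $\iota$.

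\begin{lemma}\label{lem:dirac}
Such a line bundle $L_0$ exists. Every other one is isomorphic to $L_a=(L_0,\nabla+ia)$ for a constant $1$-form $a\in\R^3$. The isomorphisms $L_{a+k}\to L_a$ are the maps $\pm e^{i\langle k,x\rangle}$, and they exist only for $k\in\Lambda^*$.
\end{lemma}
\begin{proof}
Let $\phi_1$ be harmonic, with poles $\frac1{2r}$ at $p_1,\dots,p_8$ and $-\frac1{2r}$ at $O$. Choose a constant $2$-form $\beta$ such that all periods of $*d\phi_1+\beta$ lie in $2\pi\Z$. Let $L'$ have curvature $i(*d\phi_1+\beta)$. Then $L_0=L'\otimes\iota^*\overline{L'}$ has curvature $i*d(\phi_1+\iota^*\phi_1)=i*d\phi_0$, and exchanging the factors is an antilinear involution.

Any two solutions differ by a flat line bundle on $T$. Two involutions of the same bundle differ by a constant phase, so they are conjugate. An isomorphism commutes with the involutions only if its value at $0$ is real.
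\end{proof}

\subsection{Framings}

Let $\tau_1,\tau_2,\tau_3$ be an orthonormal basis of $\mathfrak{so}(3)$ with $[\tau_i,\tau_j]=-\sum_k\varepsilon_{ijk}\tau_k$, and put $\hat x=x/r$. The Euclidean Dirac monopole of mass $\lambda$ is
\[
c_{\mathrm{Eu}}^\lambda=\Big(-\frac1r(\hat x\times\tau)\cdot dx,\ \Big(\lambda-\frac1r\Big)\hat x\cdot\tau\Big).
\]
It is symmetric for the trivial lift of $x\mapsto-x$.

Fix $\varepsilon>0$ such that the balls of radius $4\varepsilon$ around $S\cup O$ are embedded and disjoint. Near $o\in O$, write $m+\phi_0=\lambda_o-\frac1r+\psi$, where $\psi$ is harmonic and $\psi(o)=0$. The difference $\lambda_o-m$ is a constant. Let $\alpha$ be the primitive of $*d\psi$ in radial gauge, and put $h=(\alpha,\psi)$. Then $h$ is smooth, $|h|\le Cr$, and $h$ does not depend on $m$ or $a$.

A \emph{framing} at $o$ is an $\iota$-equivariant trivialization over $B_{4\varepsilon}(o)\setminus\{o\}$ in which $\sigma=\hat x\cdot\tau$ and $c_D=c_{\mathrm{Eu}}^{\lambda_o}+h\sigma$. Without equivariance such trivializations form a circle, since both sides have the same curvature. The antilinear involution acts on this circle as a reflection. So there are exactly two framings at each $o$. A choice of framings extends $\R\sigma\oplus L$ over $O$ to a bundle as in Definition~\ref{def:monopole}.

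\begin{proposition}\label{prop:framed}
For each type, the framed Dirac monopoles of mass $m$ and of that type are parametrized, up to isomorphism, by $a\in\R^3/2\Lambda^*$.
\end{proposition}
\begin{proof}
Composition with $e^{i\langle a,x-o\rangle}$ turns framings of $L_0$ into framings of $L_a$. So the framed Dirac monopoles are labelled by $(a,s)\in\R^3\times\{\pm1\}^O$. By Lemma~\ref{lem:dirac}, the identifications are
\[
(a,s_o)\sim(a+k,\pm e^{i\langle k,o\rangle}s_o),\qquad k\in\Lambda^*.
\]
The quotient consists of $2^8/2^4=16$ copies of $\R^3/2\Lambda^*$.

Changing $s_o$ reglues the bundle by the rotation through $\pi$ about $\hat x$. This map $\R P^2\to\SO(3)$ is nontrivial on $\pi_1$. So the type changes by the class of a noncontractible loop in the link of $o$, which is $(2o,1)\in H$. These classes generate $H$. Hence all sixteen types occur, each of them once.
\end{proof}

From now on we use framings of type $w(p)$. Our parameter space is
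\[
\cU=(m_0,\infty)\times\R^3/2\Lambda^*\ni y=(m,a),
\]
where $m_0$ is large. Tangent vectors to $\cU$ are identified with constant real pairs $\zeta=(\dot a,\dot m)$.

\section{Approximate Solutions}\label{s:approx}

\subsection{Pre-gluing}

The PS monopole of mass $\lambda$ is
\[
c_{PS}^\lambda=c_{\mathrm{Eu}}^\lambda+\Big(\frac{\lambda}{\sinh\lambda r}(\hat x\times\tau)\cdot dx,\ \lambda(\coth\lambda r-1)\,\hat x\cdot\tau\Big).
\]
It is smooth, irreducible and symmetric. We need three standard facts about monopoles on $\R^3$.
\begin{itemize}
\item If the energy is finite, then $|\Phi|$ has a limit $\lambda$ at infinity, and $\int|d_A\Phi|^2=4\pi\lambda k$ for an integer $k$ (\cite[Chapter IV]{JT}).
\item If $k=1$ and $\Phi(0)=0$, then the monopole is $c_{PS}^\lambda$ (\cite{AH}).
\item The $L^2$ kernel of $D$ at $c^\lambda_{PS}$, with no parity imposed, is spanned by $(d_A\Phi,0)$ and its images under $I_1,I_2,I_3$ (\cite{Tau,AH}). The components of these pairs are even.
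\end{itemize}

Let $\chi$ be a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $y\in\cU$, let $c_\app(y)$ be $c_D$ outside the balls $B_{2\varepsilon}(o)$. On $B_{4\varepsilon}(o)$, with $\lambda=\lambda_o$, it is
\begin{equation}\label{eq:app}
c_\app=c_{\mathrm{Eu}}^\lambda+\chi(r/\varepsilon)(c_{PS}^\lambda-c_{\mathrm{Eu}}^\lambda)+(1-\chi(\lambda r))\,h\sigma .
\end{equation}
This is a configuration on the bundle of type $w(p)$.

\subsection{Error Term Estimation}

Let $T_m$ be the torus with its metric multiplied by $m^2$. The Bogomolny equation is preserved if Higgs fields are divided by $m$, and we make this change whenever we work on $T_m$. On $T_m$ the local masses are $1+O(m^{-1})$. The curvature and Higgs field of $c_\app$ away from $S$, and the curvature of its lift near $S$, are bounded with all derivatives. So the elliptic estimates and Sobolev inequalities on unit balls are uniform in $y$.

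From now on $r$ is the distance to $O$ in $T_m$. We put $\sigma'=(1-\chi(r))\sigma$.

\begin{lemma}\label{lem:error}
The following hold on $T_m$, with constants independent of $y$.
\begin{steps}
\item The error $e=e(c_\app)$ satisfies $|\nabla^ke|\le C_km^{-2}e^{-r/2}$.
\item Let $\zeta\in T_y\cU$ have pointwise norm one on $T_m$. Up to an infinitesimal gauge transformation vanishing near $S$, the derivative of $c_\app$ along $\zeta$ is a pair $v$ with
\[
|\nabla^k(v-\zeta\sigma')|+|\nabla^kDv|\le C_ke^{-r/2}.
\]
\end{steps}
The left hand sides vanish for $r\ge3\varepsilon m$.
\end{lemma}
\begin{proof}
On $T_m$, the pair $h$ and its derivatives are $O(m^{-2}(1+r))$. For $r\ge1$, the pair $c_{PS}-c_{\mathrm{Eu}}$ and its derivatives are $O(e^{-3r/4})$. The pairs $c_{PS}$ and $c_{\mathrm{Eu}}+h\sigma$ are exact solutions. So every term of $e$ is of one of three kinds:
\begin{itemize}
\item a derivative of $\chi(\lambda r)$ times $h$;
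\item a product of $h$ and $c_{PS}-c_{\mathrm{Eu}}$, supported in $\lambda r\ge1$;
\item a term containing $c_{PS}-c_{\mathrm{Eu}}$, supported in $r\ge\varepsilon m$.
\end{itemize}
This proves (1).

Differentiating \eqref{eq:app} in $m$ gives $\dot m(0,\sigma')+O(e^{-r/2})$. When $a$ varies, \eqref{eq:app} does not change in the framing. So the derivative is
\[
\Big(\dot a-d\sum_o\chi_o\langle\dot a,x-o\rangle\Big)\sigma,
\]
where $\chi_o$ is a radial cut-off equal to $1$ on $r\le2\varepsilon m$ and supported in $r<3\varepsilon m$. Now apply the infinitesimal gauge transformation generated by $\sum_o\chi_o\langle\dot a,x-o\rangle\sigma'$, with the sign that cancels the exact term. The result is $\dot a\sigma'+O(e^{-r/2})$, because $\nabla_A\sigma'=O(e^{-3r/4})$. The same bound, together with $[\Phi,\sigma']=0$, controls $D(\zeta\sigma')$.
\end{proof}

\section{Genuine Solutions}\label{s:genuine}

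In this section the norms are taken on $T_m$ with respect to $c_\app(y)$, unless stated otherwise. Constants do not depend on $y$, and $m_0$ is increased when necessary.

\subsection{Sobolev Spaces}

Let $D_0(a,\varphi)=(*da-d\varphi,-d^*a)$ on real pairs. It is self-adjoint and its square is the Hodge Laplacian. Denoting mean values by a bar, we have the scale-invariant Sobolev inequality and its dual:
\begin{equation}\label{eq:sobolev}
\|f-\bar f\|_{L^6}\le C\|df\|_{L^2},\qquad \|\zeta-\bar\zeta\|_{L^2}\le C\|D_0\zeta\|_{L^{6/5}} .
\end{equation}
We measure values of $D$ in the norm
\[
\|f\|_*=\|f\|_{L^2_2}+\sup_{u\ne0}\frac{\langle f,u\rangle}{\|u\|_\cE}.
\]
The first part of the next lemma takes the place of the Hardy inequality in \cite{WK}.

\begin{lemma}\label{lem:products}
\begin{steps}
\item On every unit ball $B$, we have $\|u\|_{L^2(B)}\le C\|u\|_\cE$. Near $S$ this holds for the lift.
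\item We have $\|\xi\#u\|_{L^2}\le C\|\xi\|_{L^2_3}\|u\|_\cE$ and $\|\xi\#\xi'\|_*\le C\|\xi\|_{L^2_3}\|\xi'\|_{L^2_3}$.
\item We have $\|e\|_*\le Cm^{-2}$ and $\|D\xi\|_*\le C\|\xi\|_{L^2_3}$. The pair $v$ of Lemma~\ref{lem:error} satisfies $\|Dv\|_*\le C$.
\end{steps}
\end{lemma}
\begin{proof}
On $B_1(o)$, the configuration $c_\app$ tends to the irreducible $c^1_{PS}$ as $m\to\infty$. By Rellich's theorem, (1) holds on this ball. Kato's inequality and \eqref{eq:sobolev} give $\||u|-\overline{|u|}\|_{L^6}\le C\|u\|_\cE$. Restricting to $B_1(o)$, we find $\overline{|u|}\le C\|u\|_\cE$. So $\|u\|_{L^6(B)}\le C\|u\|_\cE$ on every unit ball. Near $S$ this also controls $\int_BV|u|^2$, and (1) follows.

For (2), cover $T_m$ by unit balls with bounded overlap, lifting those centred on $S$. The embedding $L^2_3\subset C^0$ gives $\sum_B\sup_B|\xi|^2\le C\|\xi\|^2_{L^2_3}$. With (1), this is the first estimate. The second follows from it, because $\langle\xi\#\xi',u\rangle=\langle\xi',\xi\#u\rangle$ and $L^2_3$ is an algebra.

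Part (3) follows from (1), Lemma~\ref{lem:error} and \eqref{eq:weitz}.
\end{proof}

\subsection{Solving Linear Equations}

\begin{theorem}\label{thm:inverse}
The operator $DD^*$ is invertible. If $DD^*u=f$, then
\[
\|u\|_\cE+\|D^*u\|_{L^2_3}+\sup_B\|u\|_{L^2_4(B)}\le C\|f\|_*,
\]
where $B$ runs over unit balls. In particular, $\cR=D^*(DD^*)^{-1}$ is a uniformly bounded right inverse of $D$. The same estimate holds for $d_1^*d_1$ at any configuration sufficiently close to $c_\app$ in $L^2_3$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:error} and \ref{lem:products}(1), $|\langle e\#u,u\rangle|\le Cm^{-2}\|u\|_\cE^2$. So \eqref{eq:weitz} shows that $\|D^*u\|_{L^2}$ is comparable to $\|u\|_\cE$. The Lax--Milgram theorem gives a solution with $\|u\|_\cE+\|D^*u\|_{L^2}\le C\|f\|_*$.

Summing the elliptic estimates for $D$ over unit balls bounds $\|D^*u\|_{L^2_3}$. The elliptic estimate for $D^*$ and Lemma~\ref{lem:products}(1) then bound $u$ on each ball. For the last assertion, note that $\|d_1u\|_{L^2}=\|u\|_\cE$ at $c_\app$. By Lemma~\ref{lem:products}(2), these norms stay comparable under a small perturbation, and the same argument applies.
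\end{proof}

\begin{proposition}\label{prop:kernel}
At $c_\app$, we have $\dim\ker D\le4$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence with $m\to\infty$ and $\xi\in\ker D$, such that $\|\xi\|_{L^2}=1$ and all four components of $\xi$ are $L^2$-orthogonal to $\sigma'$. The $\xi$ are bounded in every $L^2_k$.
\begin{steps}
\item \textbf{Near $O$ and $S$.} A local limit of $\xi$ at $o\in O$ is an $L^2$ element of the kernel for $c^1_{PS}$ with odd components. So it is zero.

A local limit at a point of $S$ is an $L^2$ element of the kernel for the abelian monopole on $\R^3$ with Higgs field $(1+V)\sigma$. Lift this monopole using the potential $1+V$ instead of $V$. It becomes a flat connection on Taub--NUT space, and the limit becomes a smooth harmonic $L^2$ form. Since Taub--NUT space is Ricci-flat, Bochner's formula shows that the limit is zero.

\item \textbf{The exterior region.} Fix a large $K$, and let $\xi'$ be $\xi$ cut off to vanish within distance $K$ of $S\cup O$. Let $D'$ be the operator of $c_D$. It differs from $D$ by $O(e^{-r/2})$ on the support of $\xi'$. By (1), $\xi-\xi'\to0$ in $L^2$, and $D'\xi'\to0$ in $L^2\cap L^{6/5}$.

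The operator $D'$ preserves the splitting $\R\sigma\oplus L$. On the support of $\xi'$ the Higgs field has norm at least $\frac12$ and the curvature is small. So \eqref{eq:weitz} shows that the $L$-component of $\xi'$ tends to zero. On the $\sigma$-component $D'$ acts as $D_0$, and the integral of this component tends to zero. So it also tends to zero in $L^2$, by \eqref{eq:sobolev}. This contradicts $\|\xi\|_{L^2}=1$.\qedhere
\end{steps}
\end{proof}

\subsection{Quadratic Terms and the Contraction Mapping Theorem}

We allow an additional small perturbation $\eta$, which will be needed in Section~\ref{s:end}.

\begin{theorem}\label{thm:solve}
There is $\delta>0$ with the following property. For $y\in\cU$ and a smooth pair $\eta$ with $\|\eta\|_{L^2_3}\le\delta$, there is a unique small $f$ such that
\[
\Psi(y,\eta):=c_\app(y)+\eta+\cR(f,0)
\]
is a monopole. It depends smoothly on $y$ and $\eta$, and $\|f\|_*\le C(m^{-2}+\|\eta\|_{L^2_3})$. If $c_\app+\eta$ is already a monopole, then $f=0$.
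\end{theorem}
\begin{proof}
Writing $\cR f$ for $\cR(f,0)$, the equation is
\[
f=-e(c_\app+\eta)-2Q(\eta,\cR f)-Q(\cR f,\cR f).
\]
By Lemma~\ref{lem:products}, $\|e(c_\app+\eta)\|_*\le C(m^{-2}+\|\eta\|_{L^2_3})$. By that lemma and Theorem~\ref{thm:inverse}, the right hand side is a contraction of a ball of fixed small radius, provided $\delta$ is small and $m_0$ is large. The solution is smooth by elliptic regularity. Smooth dependence follows from the implicit function theorem.
\end{proof}

The construction commutes with gauge transformations and does not depend on the scale used to measure it. It therefore defines a smooth map $\Psi=\Psi(\cdot,0):\cU\to\M(p)$.

\subsection{The Asymptotic Metric}

Let $g^\infty$ and $\omega_b^\infty$ be $\vol(T)$ times the flat metric and K\"ahler forms on constant pairs. On a level set of $m$, the form $\omega^\infty_1$ restricts to $\pm\vol(T)\,da_2\wedge da_3$, and cyclically, with a common sign.

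\begin{proposition}\label{prop:metric}
The space $\M(p)$ has dimension $4$, and $\Psi$ is a local diffeomorphism. For the $L^2$ metric defined on $T$,
\begin{equation}\label{eq:asymp}
\Psi^*g=g^\infty+O(m^{-3/2}),\qquad\Psi^*\omega_b=\omega_b^\infty+O(m^{-3/2}).
\end{equation}
Moreover, $\K^{1/2}\circ\Psi=m\vol(T)^{1/2}+O(1)$ and $\partial_m(\K\circ\Psi)>0$.
\end{proposition}
\begin{proof}
Write $\Psi(y)=c_\app+\xi$ with $\xi=D^*u$. By Theorems~\ref{thm:inverse} and \ref{thm:solve}, both $\|\xi\|_{L^2_3}$ and $\sup_B\|u\|_{L^2_4(B)}$ are $O(m^{-2})$. Let $\zeta$ and $v$ be as in Lemma~\ref{lem:error}, so that $\|v\|_{L^2_3}\le Cm^{3/2}$. Differentiating $\xi=D^*u$ and $D\xi+(Q(\xi,\xi)+e,0)=0$ gives
\[
\dot\xi=D^*\dot u+v\#u,\qquad D\dot\xi+2(Q(\xi,\dot\xi),0)=-(d_2v,0)+v\#\xi .
\]
Here $\|v\#u\|_{L^2_3}$ and $\|v\#\xi\|_*$ are $O(m^{-1/2})$, and $\|d_2v\|_*\le C$. Theorem~\ref{thm:inverse} applied to $\dot u$ gives $\|\dot\xi\|_{L^2_3}\le C$.

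Let $d_1'$ be the operator $d_1$ at $\Psi(y)$. The horizontal representative of $d\Psi(\zeta)$ is $v+\dot\xi-d_1'u_0$, where $d_1'^*d_1'u_0=d_1'^*(v+\dot\xi)$. The right hand side is bounded in $\|\cdot\|_*$ by Lemma~\ref{lem:products}. Hence Theorem~\ref{thm:inverse} gives
\begin{equation}\label{eq:u0}
\|d_1'u_0\|_{L^2}+\sup|u_0|\le C .
\end{equation}
So $d\Psi(\zeta)$ is within bounded $L^2$ distance of $\zeta\sigma'$. The norm of $\zeta\sigma'$ is $(m^3\vol T)^{1/2}+O(1)$, and $\zeta\mapsto\zeta\sigma'$ commutes with the $I_b$. Scaling back to $T$ proves \eqref{eq:asymp}.

The statements about $\K$ follow from the same estimate, since $\Phi=m\sigma'+O(1)$ in $L^2(T)$. Finally, $\Psi$ is an immersion, so $\operatorname{ind}D\ge4$. Proposition~\ref{prop:kernel} gives equality.
\end{proof}

\section{The End of the Moduli Space}\label{s:end}

\subsection{Monopoles of Large Mass}

\begin{proposition}\label{prop:structure}
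Let $p_i\to p$ in $\cP$, and let $c_i\in\M(p_i)$ with $\K(c_i)\to\infty$. After passing to a subsequence and changing gauge, there are $y_i\in\cU$ with $m(y_i)\to\infty$ and $\|c_i-c_\app(y_i)\|_{L^2_3}\to0$.
\end{proposition}
\begin{proof}
The mean values $\bar m_i$ tend to infinity, and we work on $T_{\bar m_i}$. There \eqref{eq:green} reads
\[
\rho_i=1+\frac1{2\dist(\cdot,S)}-\int\frac{d\mu_i}{4\pi\dist}+O(\bar m_i^{-1}),
\]
and $\mu_i$ still has mass $32\pi$. By Lemma~\ref{lem:local}, the $c_i$ are bounded with all derivatives modulo gauge, and they have limits along any sequence of base points. In such a limit, $\rho$ is $1$ or $1+V$, minus the Newtonian potential of the local limit $\mu_\infty$ of $\mu_i$. This is because the part of $\mu_i$ at distance greater than $K$ contributes $O(K^{-1})$.

\begin{steps}
\item \textbf{The fixed points absorb all of $\mu_i$.} Take $o\in O$ as base point. Since $\Phi_i(o)=0$, the limit has $\mu_\infty\neq0$. Its energy is
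\[
\int|d_A\Phi|^2=\int|d\rho|^2+\int\rho\,d\mu_\infty=\int(1-\rho)\,d\mu_\infty+\int\rho\,d\mu_\infty=\mu_\infty(\R^3).
\]
So it has finite energy and mass $1$, and $\mu_\infty(\R^3)=4\pi k_o$ with $k_o\ge1$ an integer. As $\sum_o4\pi k_o\le32\pi$, every $k_o$ is $1$, and the limit is $c^1_{PS}$. The convergence takes place in the radial gauge at $o$, which is equivariant.

Choose $K_i\to\infty$ so slowly that $c_i-c^1_{PS}\to0$ on $B_{4K_i}(o)$, faster than any power of $K_i$ in every $C^k$ norm. We may also arrange that $\mu_i(\{r\ge K_i\})\to0$. Limits along base points in $\{r\ge K_i\}$ then have $\mu_\infty=0$. So they are reducible, with $\rho=1$ or $\rho=1+V$. In particular, $\rho_i\ge\frac12$ on $\{r\ge K_i\}$. After a small equivariant gauge transformation, we may assume that $\sigma_i=\Phi_i/\rho_i$ equals $\hat x\cdot\tau$ on $\{1\le r\le3K_i\}$.

\item \textbf{The exterior is almost abelian.} On $\{r\ge K_i\}$, write $c_i=\hat c_i+(b_i,0)$, where $\sigma_i$ is parallel for $\hat c_i$ and $b_i\perp\sigma_i$. Then $|b_i|=|\nabla_A\sigma_i|$, so $\|b_i\|^2_{L^2}\le2\mu_i(\{r\ge K_i\})\to0$. The Bogomolny equation gives
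\[
d_A(d_A\sigma)=\rho*[d_A\sigma,\sigma],\qquad d_A^*(\rho^2d_A\sigma)=\rho^2|d_A\sigma|^2\sigma .
\]
Away from $S$, this is a linear elliptic system for $d_A\sigma$ with uniformly bounded coefficients. On unit balls around $S$, the lifts converge smoothly to reducible limits. Hence $b_i\to0$ in $L^2_k(\{r\ge2K_i\})$ for every $k$. Also $e(\hat c_i)=-\frac12*[b_i\wedge b_i]$, which is a multiple of $\sigma_i$.

\item \textbf{An exact Dirac monopole.} Extend $\sigma_i$ by $\hat x\cdot\tau$ to $\{0<r\le1\}$. On $\{2K_i\le r\le3K_i\}$, interpolate between $c^1_{\mathrm{Eu}}$ and $\hat c_i$. This gives a reducible $\check c_i$ on $T\setminus(S\cup O)$, equal to $c^1_{\mathrm{Eu}}$ for $r\le2K_i$. Its error is $f_i\sigma_i$, where the real $1$-form $f_i$ tends to zero in $L^{6/5}$ and in every $L^2_k$.

The components of $f_i$ are odd, so they have mean zero. Hence there is a real pair $\zeta_i$ of mean zero, with even components, such that $D_0\zeta_i=(-f_i,0)$. By \eqref{eq:sobolev}, $\zeta_i\to0$ in $L^2$. The lift of $\zeta_i$ near $S$ is an $L^2$ solution of a first order elliptic system on a punctured $4$-ball, so it is a solution across the origin. By elliptic estimates, $\zeta_i\to0$ in every $L^2_k$.

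Now $\check c_i+\zeta_i\sigma_i$ is an exact abelian solution with the poles of $\phi_0$. So it is a Dirac monopole, and its local masses tend to $1$.

\item \textbf{Comparison.} Near $o$, a framing of this Dirac monopole is obtained by putting the $1$-form part of $\zeta_i$ in radial gauge. This is done by $\exp(\nu_i\sigma_i)$, where $\nu_i$ is odd and $|\nu_i|\le r\sup|\zeta_i|$. By Proposition~\ref{prop:framed}, the framed Dirac monopole is a point $y_i\in\cU$.

Identify the bundle of $c_\app(y_i)$ with that of $c_i$ by this gauge transformation, cut off outside $\{r\le2\}$. On $\{r\le2K_i\}$, the difference $c_\app(y_i)-c^1_{PS}$ is then $\zeta_i\sigma'+o(1)e^{-r/2}$, with all derivatives. On $\{r\ge2K_i\}$, the difference $c_\app(y_i)-c_i$ is $\zeta_i\sigma_i-(b_i,0)$, up to the interpolation terms and $O(e^{-r/2})$. All these terms tend to zero in $L^2_3$.\qedhere
\end{steps}
\end{proof}

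\begin{proposition}\label{prop:onto}
There is a constant $\K_0$, locally uniform in $p$, such that $\Psi$ is a finite covering over $\{\K>\K_0\}\subset\M(p)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:metric}, $\Psi$ is a proper local diffeomorphism over $\{\K>\K_1\}$ for some $\K_1$. So its image is open and closed in this set. It remains to show that the image contains all points with $\K$ large.

Suppose that $c_i$ is not in the image and $\K(c_i)\to\infty$. By Proposition~\ref{prop:structure}, $c_i=c_\app(y_i)+\eta_i$ with $\|\eta_i\|_{L^2_3}\to0$. By Theorem~\ref{thm:solve}, $s\mapsto\Psi(y_i,s\eta_i)$ is a path of monopoles from $\Psi(y_i)$ to $c_i$. This path stays in $\{\K>\K_1\}$ for large $i$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ALH}}

By Lemma~\ref{lem:irred} and Propositions~\ref{prop:smooth}, \ref{prop:proper} and \ref{prop:metric}, $\M(p)$ is a nonempty complete hyperk\"ahler $4$-manifold with no compact component. For large $\K_0$, the set $\{\K>\K_0\}$ has compact complement. It is connected, because its preimage in $\cU$ is the region above a graph over $\R^3/2\Lambda^*$. So $\M(p)$ is connected and has one end.

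Consider $\Psi^*g$ on the universal cover of $\cU$. By \eqref{eq:asymp}, a point with $m$ large is the centre of a ball of radius comparable to $m$ on which the metric is $C^0$-close to the Euclidean one. A Ricci-flat ball of radius $R$ with almost Euclidean volume has $|\Rm|\le CR^{-2}$ at its centre (\cite{And}). Thus $|\Rm|\le Cm^{-2}$, and $\int|\Rm|^2<\infty$.

Since $\K^{1/2}$ is $1$-Lipschitz, Proposition~\ref{prop:metric} also shows that balls of radius $R$ have volume $O(R)$. The only flat hyperk\"ahler $4$-manifolds with linear volume growth are the products $\R\times T^3$, which have two ends. So $\M(p)$ is not flat, and Theorem~\ref{thm:SZ} applies. \qed

\section{Periods}\label{s:periods}

\subsection{Line Bundles on the Moduli Space}

\begin{lemma}\label{lem:family}
The spaces $\M(p)$ form a smooth fibre bundle over $\cP$, and their K\"ahler forms vary smoothly.
\end{lemma}
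\begin{proof}
Near a given $p$, move the singularities by diffeomorphisms of $T$ that commute with $\iota$, are translations near $S$, and are the identity near $O$. This turns a variation of $p$ into a variation of the metric away from $S\cup O$. Since $D$ is onto, the union of the $\M(p)$ is a manifold, and its projection to $\cP$ is a submersion. By Proposition~\ref{prop:proper}, $(p,\K)$ is proper. By Propositions~\ref{prop:metric} and \ref{prop:onto}, $\K$ has no large critical value on the fibres, locally uniformly in $p$. Ehresmann's theorem applies.
\end{proof}

The set $\cP$ is the complement of a locally finite union of affine subspaces of codimension $3$. So it is connected and simply connected. We may therefore identify all the lattices $H_2(\M(p);\Z)$ with a single lattice $\mathbf H$. The period maps $\varpi_p:\mathbf H\to\R^3$ depend continuously on $p$.

Let $n$ be the degree of the covering in Proposition~\ref{prop:onto}. It is a covering between spaces homotopy equivalent to $3$-tori, so the image of $H_2(\cU)$ has index $n^2$ in $\rad$. By \eqref{eq:asymp}, the periods of $H_2(\cU)$ are those of the forms $\omega^\infty_b$. These are generated by the vectors $\vol(T)\,k\times k'$ with $k,k'\in2\Lambda^*$, so they form the lattice $16\pi^2\Lambda$. Hence
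\begin{equation}\label{eq:index}
\Lambda':=\varpi_p(\rad)\ \text{ contains }\ 16\pi^2\Lambda\ \text{ with index }n^2 .
\end{equation}
By continuity, $\varpi_p|_\rad$ and $n$ do not depend on $p$.

\begin{proposition}\label{prop:affine}
There are $v_1,\dots,v_8\in\mathbf H$ such that $\varpi_p(v_j)-32\pi^2n^{-1}p_j$ does not depend on $p$.
\end{proposition}
\begin{proof}
\begin{steps}
\item \textbf{The line bundles.} Over the origin of the lift at $p_j$, the circle rotates a plane in the fibre of $E$. Gauge transformations commute with the circle, so they rotate this plane too. We obtain a complex line bundle $N_j\to\M(p)$, with a connection induced by the Coulomb connection. By Proposition~\ref{prop:smooth}(1), its curvature $\Theta_j$ is anti-self-dual. Thus $\Theta_j\wedge\omega_b=0$.

\item \textbf{Holonomy at infinity.} On the universal cover of $\cU$, the Dirac monopoles $L_a$ all live on one bundle, which trivializes $\Psi^*N_j$. In this trivialization the connection form is, up to sign, the value at $p_j$ of the section $u_0$ in the proof of Proposition~\ref{prop:metric}. A unit vector in $T\cU$ has pointwise norm comparable to $m^{-1}$ on $T_m$. So the connection form is $O(m^{-1})$ by \eqref{eq:u0}.

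The deck transformation by $k\in2\Lambda^*$ is induced by $e^{i\langle k,x\rangle}$, which acts on $N_j$ through the angle $\pm\langle k,p_j\rangle$. Hence $\Psi^*N_j$ has a trivialization over $\cU$ with connection form
\[
\pm\langle p_j,da\rangle+O(m^{-1}).
\]
Since $H^2(T^3;\Z)$ is torsion free, $N_j$ itself is trivial on the end of $\M(p)$.

\item \textbf{Stokes' theorem.} Choose a trivialization on the end, with connection form $\vartheta$. Let $v_j$ be the homology class of the zero set of a generic extension of it. Modulo $\rad$, the class $v_j$ is determined by $c_1(N_j)$, so it is independent of $p$. Since $\Theta_j\wedge\omega_b=0$, Stokes' theorem gives
\[
2\pi\int_{v_j}\omega_b=\pm\frac1n\int_{\{m=R\}}\Psi^*(\vartheta\wedge\omega_b)
\]
for all large $R$. The form $\Psi^*\vartheta$ differs from the one in (2) by a closed form with periods in $2\pi\Z$. This closed form contributes an element of $\mathbb Q\Lambda'$ to $\varpi_p(v_j)$.

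Now let $R\to\infty$, and use \eqref{eq:asymp} together with $\vol(T)\vol(\R^3/2\Lambda^*)=64\pi^3$. After changing the sign of $v_j$ if necessary, we obtain
\[
\varpi_p(v_j)\in32\pi^2n^{-1}p_j+\mathbb Q\Lambda'.
\]
A continuous function from $\cP$ to a countable subset of $\R^3$ is constant.\qedhere
\end{steps}
\end{proof}

The $p_j$ vary independently, while the periods of $\rad$ are constant. So the $v_j$ are linearly independent modulo $\rad$, and they span $(\mathbf H/\rad)\otimes\R$. It follows that
\begin{equation}\label{eq:affine}
\varpi_p(v)=\ell(v)\cdot p+\varpi_0(v),
\end{equation}
where $\ell:(\mathbf H/\rad)\otimes\R\to\R^8$ is the linear isomorphism with $\ell(v_j)=32\pi^2n^{-1}e_j$, and $\varpi_0$ is a fixed homomorphism. We use \eqref{eq:affine} to define $\varpi_p$ for all $p\in(\R^3)^8$. Then $p\mapsto\varpi_p$ is a bijection onto the set of all homomorphisms $\mathbf H\to\R^3$ with the given restriction to $\rad$.

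\subsection{Proof of Theorem~\ref{thm:periods}}

Let $\mathcal W$ be the set of $p\in(\R^3)^8$ such that $\varpi_p$ vanishes on some class of square $-2$. Thus
\[
\mathcal W=\bigcup_v\{p:\ell(v)\cdot p+\varpi_0(v)\in\Lambda'\},
\]
where $v$ runs over lifts of the roots of $\mathbf H/\rad$. This is a union of affine subspaces of codimension $3$, which we call walls. They have $120$ different directions.

\begin{steps}
\item \textbf{The possible walls.} By Theorems~\ref{thm:ALH} and \ref{thm:CC}, $\mathcal W$ is disjoint from $\cP$. So each wall has the form $\{x\cdot p=\lambda\}$, where $\lambda\in\Lambda$ and $x$ is either a root of $E_8$ or one of the $2e_j$.

\item \textbf{Symmetry.} Let $G$ be the group of transformations of $(\R^3)^8$ generated by permutations, by changes of an even number of signs, and by translations $(\lambda_1,\dots,\lambda_8)\in\Lambda^8$ with $\sum\lambda_j\in2\Lambda$. It preserves $\cP$ and the set $S$. By \eqref{eq:type}, it also preserves the type.

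So $\M(\gamma p)$ and $\M(p)$ are the same hyperk\"ahler manifold for $\gamma\in G$. Hence $\varpi_{\gamma p}=\varpi_p\circ\gamma_*$ for an automorphism $\gamma_*$ of the lattice $\mathbf H$, which is independent of $p\in\cP$ by connectedness. Both sides are affine in $p$, so this holds for all $p$. Therefore $\mathcal W$ is $G$-invariant.

\item \textbf{The walls are those of $E_8$.} The directions in (1) fall into three $G$-orbits: the $56$ directions $e_i\pm e_j$, the $64$ half-integral roots, and the $8$ directions $e_j$. The only union of orbits with $120$ elements consists of the first two.

For a root $\alpha$ and $\lambda\in\Lambda$, the translation by $\beta\otimes\lambda$ belongs to $G$ whenever $\beta=\pm e_i\pm e_j$. We can choose $\beta$ with $\alpha\cdot\beta=1$. So $G$ permutes the subspaces $\{\alpha\cdot p=\lambda\}$, $\lambda\in\Lambda$, transitively, and all of them are walls.

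\item \textbf{The constants.} Let $v$ be a lift of a root of $\mathbf H/\rad$. By (3), $\ell(v)=\kappa\alpha$ for a root $\alpha$ and some $\kappa>0$, and $\kappa\Lambda+\varpi_0(v)=\Lambda'$. Hence $\Lambda'=\kappa\Lambda$ and $\varpi_0(v)\in\Lambda'$. In particular, $\kappa$ does not depend on $v$. The linear map $\kappa^{-1}\ell$ takes roots bijectively to roots, so it is an isometry $\mathbf H/\rad\cong E_8(-1)$. Under this isometry, $\varpi_p\equiv\kappa h_p$ modulo $\kappa\Lambda$.

By \eqref{eq:index}, $\kappa=16\pi^2/k$ for a positive integer $k$ with $k^3=n^2$. On the other hand, $\kappa^{-1}\ell(v_j)=\frac kn\cdot2e_j$ lies in $E_8$. So $n$ divides $k$, which forces $k=n=1$.
\end{steps}
Thus $\kappa=16\pi^2$, and $\Psi$ is a diffeomorphism over the end. Together with \eqref{eq:asymp}, this proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:modular}}

\begin{lemma}\label{lem:frame}
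Let $h:E_8\to T$ be a homomorphism which vanishes on no root. Then there is $w\in W(E_8)$ such that $h(w(2e_j))\ne0$ for $j=1,\dots,8$.
\end{lemma}
\begin{proof}
The $2160$ vectors of norm $4$ in $E_8$ fall into $135$ classes modulo $2E_8$, each with $16$ elements. One class is $\{\pm2e_j\}$, and $W(E_8)$ permutes the classes transitively (\cite[Chapter 4]{CS}).

Every nonzero vector of $\ker h$ has norm at least $4$. So its vectors of norm $4$ make mutual angles of at least $60^\circ$. The kissing number in dimension $8$ is $240$, by the theorem of Levenshtein and of Odlyzko and Sloane (\cite[Chapter 13]{CS}). Hence $\ker h$ contains at most $120$ pairs $\pm x$ of norm $4$. Since $120<135$, one of the classes contains none of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Let $X$ be an ALH gravitational instanton with period map $\varpi_X$. Put $\Lambda=(16\pi^2)^{-1}\varpi_X(\rad)$, and consider the family $\M(p)$ for this lattice.

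By Theorem~\ref{thm:CC}, we may identify $X$ with a fibre of this family by a diffeomorphism. Then $\varpi_X$ and $\varpi_p$ map $\rad$ onto the same lattice with the same orientation. After composing with a diffeomorphism induced by $\mathrm{SL}(3,\Z)$, we may assume that they agree on $\rad$. By \eqref{eq:affine}, $\varpi_X=\varpi_q$ for a unique $q\in(\R^3)^8$.

By Theorem~\ref{thm:CC}, $q\notin\mathcal W$. By the previous subsection, this means that $h_q$ vanishes on no root. Choose $w$ for $h_q$ as in Lemma~\ref{lem:frame}, and change the identification by Dehn twists which induce $w$. Now $\varpi_X=\varpi_p$ with $h_p=h_q\circ w$, so $p$ is admissible. By Lemma~\ref{lem:family}, $X$ and $\M(p)$ are related by a diffeomorphism which identifies their period maps. The last part of Theorem~\ref{thm:CC} gives the required isometry.
\end{proof}

\end{document}
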